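\documentclass[12pt,a4paper,reqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\Pr{{\mathbb P}}
\def\org{\mathbf{0}}
\def\ett{\mathbf{1}}
\def\eps{\varepsilon}
\def\coex{\mathscr{C}}
\def\Rect{\mathcal{R}}
\def\le{\leqslant}
\def\ge{\geqslant}

\newtheorem{thm}{Theorem}
\newtheorem{lma}[thm]{Lemma}

\begin{document}

\title{The two-type Richardson model\\ near equal intensities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent In the two-type Richardson model on $\Z^2$, infections with
intensities $1$ and $\lambda$ can coexist if and only if $\lambda=1$. We study
the transition between the two regimes. For the extinction time $\zeta_\lambda$
of the weaker type, we prove that $\sqrt{2(\lambda-1)}\log\zeta_\lambda$
converges as $\lambda\downarrow1$, almost surely on the event of coexistence at
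$\lambda=1$. The limit is a centro-affine length on the boundary of the
asymptotic shape, and is at most $\pi$. It is positive with positive probability
precisely when the curvature of the shape is not purely singular. With no
assumption on the shape, we show that with positive probability $\zeta_\lambda$
outgrows every power of $1/(\lambda-1)$, and that coexistence is possible when
one type has at time $t$ an advantage as large as $t^{-o(1)}$.
\end{abstract}

\section{Introduction}

The two-type Richardson model was proposed by H\"aggstr\"om and
Pemantle~\cite{HP98} as a description of two species competing for space. At
time zero the site $\org=(0,0)$ of $\Z^2$ carries a type~1 infection and the site
$\ett=(1,0)$ carries a type~2 infection. A site of type~1 passes its type to each
uninfected neighbor at rate $1$, a site of type~2 does so at rate $\lambda\ge1$,
and no site ever changes type. We write $\coex$ for the event of
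\emph{coexistence}, on which both types reach infinitely many sites.

It was proved in~\cite{HP98} that $\Pr(\coex)>0$ for $\lambda=1$ (see
\cite{GM05,Hof05} for higher dimensions), and conjectured that $\Pr(\coex)=0$
for $\lambda>1$. The conjecture was verified for all but countably many
$\lambda$ in~\cite{HP00}, and in the half-plane by Ahlberg, Deijfen and
Hoffman~\cite{ADH}. Very recently Amir, Elboim and Kozma~\cite{AEK} settled it
in the full plane, using the strict convexity of the asymptotic shape obtained
in~\cite{OAI}. The model thus has a phase transition at $\lambda=1$. These
results do not describe the transition. How long does it take for a small
advantage to eliminate the weaker type? And how small must an advantage be if it
is never to do so? These two questions are the subject of this paper.

We construct all processes from one family $\{\tau(e)\}$ of independent unit
exponential edge weights, letting type~1 cross the edge $e$ in time $\tau(e)$ and
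type~2 in time $\tau(e)/\lambda$. Let $\zeta_\lambda$ be the supremum of the
times at which type~1 infects a site. For $\lambda=1$, let $V_i$ be the set
eventually occupied by type~$i$, let $\coex_0$ be the event that $V_1$ and $V_2$
are both infinite, and let $\Theta_i\subset\R/2\pi\Z$ be the set of limit points
of $\arg x$ as $x\to\infty$ in $V_i$.

Let $\mu$ be the limiting norm of first passage percolation with these weights,
so that $A=\{\mu\le1\}$ is the asymptotic shape, and put
$m(\varphi)=\mu(\cos\varphi,\sin\varphi)$. By convexity, $\nu:=m+m''$ is a
finite measure on the circle; it records the curvature of $\partial A$. With
$\kappa$ denoting the density of its absolutely continuous part, the
\emph{centro-affine arc length} is the measure
$$
\ell(d\varphi):=\sqrt{\kappa(\varphi)/m(\varphi)}\,d\varphi .
$$
If $A$ were a disk, $\ell$ would be ordinary angle. For a finite non-atomic
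measure $\sigma$ on the circle, let $d_\sigma(\alpha,\beta)$ be the smaller of
the $\sigma$-masses of the two arcs joining $\alpha$ and $\beta$. This is a
continuous pseudo-metric.

\begin{thm}\label{thm:time}
Almost surely on $\coex_0$,
\begin{equation}\label{eq:law}
\lim_{\lambda\downarrow1}\sqrt{2(\lambda-1)}\,\log\zeta_\lambda
=\rho:=\max_\varphi d_\ell(\varphi,\Theta_2).
\end{equation}
Here $\rho\le\pi$, and $\Pr(\coex_0\cap\{\rho>0\})>0$ if and only if $\ell\ne0$.
Moreover, whether or not $\ell\neq0$, there is $c>0$ such that with positive
probability $\coex_0$ occurs and
\begin{equation}\label{eq:quasi}
\zeta_\lambda\ge\exp\Big(\big(\log\tfrac1{\lambda-1}\big)^{1+c}\Big)
\quad\text{for all $\lambda>1$ sufficiently close to $1$.}
\end{equation}
\end{thm}

The time scale of exclusion is therefore not governed by a critical exponent.
It diverges faster than any power of $1/(\lambda-1)$, and if $\ell\ne0$ it has
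the essential singularity $\exp(\rho/\sqrt{2(\lambda-1)})$ to leading order in
the exponent.

For the second question we let the advantage fade with time.

\begin{thm}\label{thm:test}
Let $\eps:[0,\infty)\to[0,1]$ be non-increasing, let $a\in(0,1]$, and give
type~2 the intensity $1+a\eps(t)$ at time $t$.
\begin{enumerate}[(a)]
\item There is an absolute constant $\alpha<1$ such that, if
$\eps(t)\le\exp(-(\log t)^\alpha)$ for large $t$, then $\Pr(\coex)>0$ for all
small $a$.
\item If $\ell\ne0$ and $\int_1^\infty\sqrt{\eps(t)}\,\frac{dt}t<\infty$, then
$\Pr(\coex)>0$ for all small $a$.
\item If $\int_1^\infty\sqrt{\eps(t)}\,\frac{dt}t=\infty$ and
$\eps(t)\ge t^{-1/4}$ for large $t$, then $\Pr(\coex)=0$ for all but countably
many $a$.
\end{enumerate}
\end{thm}

Part~(a) allows type~2 to accumulate a lead of $t^{1-o(1)}$ by time $t$. This is
far beyond the fluctuations of the growth, and yet type~1 survives. If
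$\ell\ne0$, then (b) and (c) form an integral test, which puts the threshold at
$\eps(t)=(\log t)^{-2}$.

Two things are not proved here. We have not removed the exceptional set in
part~(c); for constant $\eps$ this is done in~\cite{AEK}. Nor do we prove that
$\ell\ne0$, which says that $\partial A$ has positive curvature in a set of
directions of positive measure. This is much weaker than the uniform curvature
hypothesis of Newman~\cite{New95}, but it does not follow from the strict
convexity and differentiability in~\cite{OAI}. According to~\cite{Spe}, positive
curvature everywhere is asserted in an unrefereed draft. That assertion would
make $\rho$ non-degenerate and part~(b) unconditional. Our proofs use neither
that draft nor the results of \cite{AEK,OAI}.

The formula~\eqref{eq:law} has a simple explanation. A path whose direction turns
by $v$ per unit of logarithmic radius is slower than a radial path by a fraction
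of about $\kappa v^2/2m$. Type~2 can afford a loss of $\lambda-1$, so its sector
widens at speed $\sqrt{2(\lambda-1)}$ in the length $\ell$ and in logarithmic
time. The proofs have three steps.

\begin{description}
\item[Step (i)] Show that $A$ has no isolated corner, even up to polynomial
precision. This is what keeps type~2 slow when nothing is assumed about $A$.
\item[Step (ii)] For an arbitrary planar norm, determine how fast a path can
turn at a prescribed loss.
\item[Step (iii)] Describe the type~2 set in terms of paths whose loss stays
within a budget, and transfer step~(ii) to the random environment.
\end{description}

Several ideas are borrowed. Encirclement by a slightly faster type goes back
to~\cite{HP00}, as does the countability argument in part~(c), and spiral
constructions appear in \cite{DHB,BS}. Summing angular displacements over scales
is Newman's method~\cite{New95}; it was applied to competition, under a curvature
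assumption, by Kordzakhia and Lalley~\cite{KL}. Step~(i) is a finite-scale
variant of the differentiability argument in~\cite{OAI}, from which we take the
use of parallel trials to show that fast crossings are rare, followed by a change
of measure as in~\cite{Cha}.

Section~2 collects the background. Steps (i), (ii) and (iii) are carried out in
Sections~3, 4 and~5, and the two theorems are proved in Sections~6 and~7.

\section{Preliminaries}

For a path $\Gamma$, not necessarily self-avoiding, $T(\Gamma)$ is the sum of its
weights, and $T(x,y)$ is the minimum of $T(\Gamma)$ over paths from $x$ to $y$.
A minimizing path is a \emph{geodesic}. We write $|\cdot|$ for the Euclidean norm.
The letters $c,C$ denote positive constants that may change from line to line,
and $C_K$ may depend on $K$.

Alexander~\cite[Theorem~3.2]{Ale} proved that
$0\le\mathbb E\,T(\org,x)-\mu(x)\le C|x|^{1/2}\log(2+|x|)$, and the probability
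that $T(\org,x)$ deviates from its mean by $u|x|^{1/2}$ is at most $Ce^{-cu}$;
see~\cite[Theorem~1.1]{DHS}. Hence, for distinct sites $x,y$ and
$u\ge C\log(2+|y-x|)$,
\begin{equation}\label{eq:conc}
\Pr\big(|T(x,y)-\mu(y-x)|>u|y-x|^{1/2}\big)\le Ce^{-cu}.
\end{equation}
By the Borel--Cantelli lemma, there is almost surely a finite $R_*$ such that
$T(\org,\ett)\le R_*^{2/3}$ and
\begin{equation}\label{eq:shape}
|T(x,y)-\mu(y-x)|\le R^{2/3}\quad\text{whenever $R\ge R_*$ and
$\mu(x),\mu(y)\le2R$.}
\end{equation}
We say that a site $x$ is \emph{at level} $R$ if $|\mu(x)-R|\le\mu(\ett)$. Let
$x(R,\varphi)$ be a site nearest to the point with direction $\varphi$ and norm
$\mu=R$. It is at level $R$.

Next we describe the two-type process through $T$. Suppose that type~2 has
intensity $1+G'(t)$ at time $t$, where $G$ is concave and non-decreasing with
$G(0)=0$. Thus $G(t)=(\lambda-1)t$ in Theorem~\ref{thm:time}, and
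$G(t)=a\int_0^t\eps$ in Theorem~\ref{thm:test}. Type~2 crosses an edge $e$ in the
time it takes for $t+G(t)$ to increase by $\tau(e)$. Ties have probability zero
for each fixed $G$; we resolve them in favor of type~1, so that the process is
defined for all $G$ at once.

Let $\Gamma$ be a path starting at $\org$ or $\ett$. Its \emph{excess} at a visit
to a site $v$ is
$$
X(v):=T(\Gamma_v)-T(\org,v),
$$
where $\Gamma_v$ is the part of $\Gamma$ up to that visit. By the triangle
inequality, the excess is non-decreasing along $\Gamma$. A path from $\ett$ is
\emph{admissible} if $X(v)<G(T(\org,v))$ at each of its visits. The following
lemma sharpens a standard comparison; see e.g.~\cite[Section~2]{AEK}.

\begin{lma}\label{lma:adm}
A site $v$ becomes type~2 if and only if some admissible path ends at $v$.
Otherwise it becomes type~1, at time $T(\org,v)$.
\end{lma}

\begin{proof}
Let $F(v)$ be the infection time of $v$. Both types cross $e$ in time at most
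$\tau(e)$, so $F(v)\le F(u)+T(u,v)$ for all $u,v$. A type~1 site is reached along
a path from $\org$, and therefore has $F(v)=T(\org,v)$. If $v$ is of type~2, let
$u$ be the first type~2 site on a geodesic from $\org$ to $v$. Type~1 attempts to
enter $u$ at time $T(\org,u)$, so $F(u)<T(\org,u)$, and hence $F(v)<T(\org,v)$.
Thus $v$ is of type~2 if and only if $F(v)<T(\org,v)$.

Along the infection path $\Gamma$ of a type~2 site we have
$T(\Gamma_v)=F(v)+G(F(v))$, so this path is admissible. Conversely, induction
along an admissible path shows that
$F(v)+G(F(v))\le T(\Gamma_v)<T(\org,v)+G(T(\org,v))$ at each visit, so that each
of its sites is of type~2.
\end{proof}

Almost surely $V_1=\{v:T(\org,v)<T(\ett,v)\}$, and $V_2$ is its complement. A
geodesic from $\org$ to a site of $V_1$ stays in $V_1$ and has zero excess. A
geodesic from $\ett$ to a site of $V_2$ stays in $V_2$ and has negative excess.
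In particular, all of $V_2$ is of type~2 for every $G$. On the other hand, a
given site $v\in V_1$ is of type~1 as soon as
$G(T(\org,v))\le T(\ett,v)-T(\org,v)$.

The deterministic counterpart of the excess is
$$
\Delta(x,y):=\mu(x)+\mu(y-x)-\mu(y)\ge0 ,
$$
which is Lipschitz in $x$ and $y$. If a path from $\org$ or $\ett$ visits $x$ at
level $R$ and later $y$ at level $R'\ge R\ge R_*$, then \eqref{eq:shape} and the
bound $X\ge-T(\org,\ett)$ give
\begin{equation}\label{eq:excess}
\Delta(x,y)\le X^+(y)-X^+(x)+4(R')^{2/3},
\end{equation}
where $X^+=\max\{X,0\}$. If the path is admissible, then also
\begin{equation}\label{eq:budget}
X^+(y)\le G\big(R'+2(R')^{2/3}\big)\le2G(R'),
\end{equation}
after increasing $R_*$ if necessary.

Finally we express $\Delta$ through $\nu$. Suppose that $x$, $y$ and $y-x$ have
directions $\alpha<\beta\le\beta'\le\alpha+\pi$; the opposite orientation is
symmetric. Let $p\le\mu$ be a linear functional with $p(y)=\mu(y)$. Then
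$\Delta(x,y)=(\mu-p)(x)+(\mu-p)(y-x)$, and solving $m+m''=\nu$ on either side of
$\beta$ yields
\begin{equation}\label{eq:tent}
\Delta(x,y)=|x|\int_{(\alpha,\beta]}\sin(\theta-\alpha)\,\nu(d\theta)
+|y-x|\int_{(\beta,\beta')}\sin(\beta'-\theta)\,\nu(d\theta).
\end{equation}

\section{A one-type lemma}

In this section we carry out step~(i). For an arc $I$, let $I^h$ denote its
$h$-neighborhood.

\begin{lma}\label{lma:corner}
Let $L=2001$. For all sufficiently small $h>0$, every arc $I$ of length at most
$h^L$ with $\nu(I)\ge h$ satisfies $\nu(I^h\setminus I)\ge h^L$.
\end{lma}

Suppose that the lemma fails for an arc $I$ and a small $h$. Until the end of the
section, limits are taken as $h\to0$ and constants are absolute. By symmetry we
may assume that $I$ contains a direction in $[-\pi/4,\pi/4]$; let $b$ be its
slope. Let $p_\pm\le\mu$ be linear functionals that agree with $\mu$ at
$(1,b\pm h/2)$. The second derivative of $s\mapsto\mu(1,s)$ is the image of
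$\cos\theta\,\nu(d\theta)$ under $s=\tan\theta$. Our assumptions thus give
$$
\delta:=\tfrac12\big(p_+(0,1)-p_-(0,1)\big)\ge h/4,\qquad
0\le(\mu-p_\pm)(1,b\pm s)\le Ch^L\quad(0\le s\le h/2).
$$
For $z=(z_1,z_2)$ put $r(z)=z_2-bz_1$ and
$q_\pm(z)=\mu(1,b)z_1+p_\pm(0,1)r(z)$, so that
$|q_\pm(z)-p_\pm(z)|\le Ch^L|z_1|$. For a path $\Gamma$ with displacement $z$
define
$$
D_\pm(\Gamma)=T(\Gamma)-q_\pm(z),\qquad
D(\Gamma)=\tfrac12\big(D_+(\Gamma)+D_-(\Gamma)\big)=D_\pm(\Gamma)\pm\delta r(z).
$$
These quantities are additive under concatenation.

Set $w_0=h^{-100}$. Let $E$ be the event that
$|T(x,y)-\mu(y-x)|\le h^{-1}|y-x|^{1/2}$ for all sites $x,y$ within distance
$w_0^{20}=h^{1-L}$ of the origin. By~\eqref{eq:conc}, $\Pr(E)\to1$. On $E$, a
path with displacement $z$ between two such sites satisfies
\begin{equation}\label{eq:lower}
D_\pm\ge-2h^{-1}|z|^{1/2},
\end{equation}
and a geodesic between two such sites satisfies
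\begin{equation}\label{eq:upper}
D_\pm\le2h^{-1}|z|^{1/2}\quad\text{provided that }0\le\pm r(z)\le hz_1/2 .
\end{equation}
Let $\Rect(n,w)=\{z\in\Z^2:0\le z_1\le n,\ |r(z)|\le w\}$. A \emph{crossing} of
$\Rect(n,w)$ is a path in it from the left column to the right column which meets
these columns only at its endpoints. We first show that fast crossings are rare,
with a bound that does not depend on the length.

\begin{lma}\label{lma:rare}
Under the above assumptions, for $n,w,s\le w_0^6$ with $w\ge10$ and $s>0$, and
for either sign,
$$
\Pr\big(\text{some crossing of $\Rect(n,w)$ has $D_\pm\le-s$}\big)\le h^{-6}w/s^2 .
$$
\end{lma}

\begin{proof}
We treat the plus sign; for the minus sign, shift the blocks below downward
instead of upward. Suppose that the probability, $P$ say, is larger. Then
$M:=\lceil1/(hP)\rceil\le2h^5s^2/w$. Stack $M$ disjoint vertical translates of
$\Rect(n,w)$ to form a \emph{block}, on which $r$ varies by at most
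$Y:=4Mw\le8h^5s^2$. With probability at least $1-e^{-1/h}$, one of them has a
crossing with $D_+\le-s$.

Let $k=\lceil6Y/h\rceil$, and take a lattice vector $v$ with $v_1=n+k$ and
$Y\le r(v)\le2Y$. Consider the translates of the block by $jv$ for
$0\le j<J:=\lceil w_0^7\rceil$. They lie within distance $w_0^{20}$ of the
origin. With probability tending to one, $E$ occurs and each of them contains a
crossing with $D_+\le-s$. Join consecutive crossings by geodesics. Each joining
displacement has $z_1=k$ and $0\le r(z)\le3Y$, so by~\eqref{eq:upper} it
contributes at most $Ch^{-1}k^{1/2}\le Chs\le s/2$. The whole path has
$D_+\le-Js/2$. This contradicts the bound $D_+\ge-Ch^{-1}(J(n+k))^{1/2}$
from~\eqref{eq:lower}, since $h^{-2}(n+k)/s^2=o(J)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lma:corner}]
Call $(n,w,s)$ \emph{slow} if, with probability at least $1/2$, every crossing of
$\Rect(n,w)$ has $D\ge s$. Let $n_0$, $K$ and $H$ be the smallest powers of two
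that exceed $h^{-2}w_0^{5/2}$, $w_0^{1/10}$ and $h^{-1}$, respectively, and let
$s_0=w_0^{3/4}$. We shall show by induction that
$$
(n_i,w_i,s_i):=\big((KH)^in_0,\ K^iw_0,\ (K/2)^is_0\big)
$$
is slow for $0\le i\le20$, and then that this is impossible for $i=20$.

\smallskip\noindent\emph{The case $i=0$.}
Suppose that with probability more than $1/2$ some crossing has $D<s_0$. Multiply
all weights in $\Rect(n_0,w_0)$ by $1-\eta$, where $\eta=c(n_0w_0)^{-1/2}$. The
relative entropy is at most $\eta^2$ per edge. By Pinsker's inequality, the law
therefore changes by at most $1/10$ in total variation if $c$ is small. After the
change, the same crossing has $D\le s_0-c\eta n_0\le s_0-cs_0/h\le-s_0$. Since
$\min\{D_+,D_-\}\le D$, one of the two events in Lemma~\ref{lma:rare} has
probability at least $1/5$. But $h^{-6}w_0/s_0^2\to0$.

\smallskip\noindent\emph{The induction step.}
Suppose that $(n,w,s)=(n_i,w_i,s_i)$ is slow. Put $N=KHn$, $Y=Kw$ and $g=h^3w$.
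The part of $\Rect(N,Y)$ above an interval is called a \emph{slab}. We divide
$\Rect(N,Y)$ into $KH$ \emph{basic} slabs of length $n$, arranged in $K$
\emph{groups} of $H$ consecutive ones. Since $n/w^3\le2h^{-2}w_0^{-1/2}$ and
$w/s^2\le w_0^{-1/2}$, the following three events have probability tending to one.
\begin{enumerate}[(A)]
\item No slab above a dyadic interval $[j2^k,(j+1)2^k]$ of length at least
$h^3g^2$ has a crossing with $\min\{D_+,D_-\}\le-g$. By Lemma~\ref{lma:rare},
this fails with probability at most
$$
C\frac N{h^3g^2}\cdot\frac{h^{-6}Y}{g^2}\le Ch^{-24}K^2w_0^{-1/2}\le Ch^6 .
$$
\item No basic slab has a crossing with $\min\{D_+,D_-\}\le-h^2s$. This fails
with probability at most $CKH\cdot h^{-10}Y/s^2\le Ch^{19}$.
\item For each group and each integer $j$ with $|j|\le Y$, the group contains a
basic slab in which every crossing within the band $\{|r-j|\le w-1\}$ has
$D\ge s$. Crossings of different basic slabs use disjoint edges, so this fails
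with probability at most $K(2Y+1)2^{-H}$.
\end{enumerate}
Assume that these events and $E$ occur. A path in $\Rect(N,Y)$ from one column to
a later one splits into a crossing of the slab between them and two paths that
each have both endpoints in a single column. By~\eqref{eq:lower}, the latter two
have $D_\pm\ge-Ch^{-1}Y^{1/2}$, and $h^{-1}Y^{1/2}$ is negligible compared with
both $h^2s$ and $g$.

We claim that every path in $\Rect(N,Y)$, with displacement $z$, has
$D_\pm\ge-\delta w/8$, and consequently
\begin{equation}\label{eq:penalty}
D\ge\delta|r(z)|-\delta w/8 .
\end{equation}
If $z_1>0$, cut the path into at most $2\log_2N+2$ pieces, each leading from the
left end to the right end of a dyadic interval. Each piece has $D_\pm\ge-2g$.
This follows from (A) if the interval has length at least $h^3g^2$, and
from~\eqref{eq:lower} otherwise. The claim follows since $g\log N=o(\delta w)$.
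If $z_1\le-CY$ with $C$ large, then $q_\pm(z)\le0$ and so $D_\pm\ge0$. If
$-CY<z_1\le0$, the claim follows from~\eqref{eq:lower}.

Now cut a crossing of $\Rect(N,Y)$ into $K$ pieces, at its first visits to the
columns that separate the groups. Suppose that on some piece $r$ moves more than
$w/2$ from its initial value. Split the piece at such a site and
apply~\eqref{eq:penalty} to both parts. This gives $D\ge\delta w/4\ge s$ for the
piece. Any other piece stays in one of the bands in~(C). Cut it at its first
visits to the columns that separate the basic slabs. By (B) and (C), it has
$D\ge s-2Hh^2s\ge s/2$. The whole crossing thus has $D\ge Ks/2$, which completes
the induction.

\smallskip\noindent\emph{The contradiction.}
For $i=20$, the numbers $n$, $w$ and $s$ are within constant factors of
$w_0^{4.72}$, $w_0^3$ and $w_0^{2.75}$. Let $\Gamma$ be a geodesic from $\org$ to
a site $z$ with $z_1=n$ and $|r(z)|\le1$. On $E$, it stays within distance $Cn$ of
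the origin and has $D(\Gamma)\le Ch^{-1}n^{1/2}$. Splitting $\Gamma$ at a site
$v$ and using~\eqref{eq:lower} on both parts, we find that
$\delta|r(v)|\le Ch^{-1}n^{1/2}$. Hence $|r(v)|\le Cw_0^{2.38}<w$, and $\Gamma$
contains a crossing of $\Rect(n,w)$. By~\eqref{eq:lower}, applied to the rest of
$\Gamma$, this crossing has $D\le Ch^{-1}n^{1/2}<s$. Since $\Pr(E)>1/2$, the
triple is not slow.
\end{proof}

\section{Three geometric lemmas}

We turn to step~(ii). For non-zero vectors we abbreviate
$d_\sigma(\arg x,\arg y)$ to $d_\sigma(x,y)$. The first lemma converts
Lemma~\ref{lma:corner} into a measure with respect to which turning is expensive.

\begin{lma}\label{lma:cantor}
There exist $\gamma>0$ and a non-atomic probability measure $\sigma_*$ on the
circle, invariant under $\varphi\mapsto\varphi+\pi$, such that for both
$\sigma=\sigma_*$ and $\sigma=\ell$,
$$
d_\sigma(x,y)\le Cu^{-\gamma}\quad\text{whenever $u\ge1$ and
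$\Delta(x,y)\le e^{-u}\mu(x)$.}
$$
\end{lma}

\begin{proof}
We first show that, for small $h$, if an arc $J$ has $\nu(J)\ge h$, then $J^{2h}$
contains two arcs of $\nu$-mass at least $h^{3L}$ at distance at least $10h^{3L}$
from each other. Put $h'=(h/2)^L$, and divide $J^{2h}$ into at most $40/h'$ arcs
of equal length between $h'/6$ and $h'/3$. Call one of them heavy if its mass is
at least $(h')^2/50$. The others have total mass less than $h'$, so some heavy arc
meets $J$. Let $I$ be the union of this arc and its two neighbors. If $I$
contained all heavy arcs, we would have $\nu(I)\ge h/2$ and
$\nu(I^{h/2}\setminus I)<h'$, contrary to Lemma~\ref{lma:corner}. Hence there are
two heavy arcs at distance at least $h'/6$, and these will do.

By symmetry $J=[-\pi/4,\pi/4]$ has positive mass. Starting from this arc and a
small $h_0$, iterate the above with $h_{k+1}=h_k^{3L}$. This produces $2^k$ arcs
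in generation~$k$. Call their closed $3h_k$-neighborhoods the $k$-\emph{cells}.
Each $k$-cell contains two $(k+1)$-cells and has $\nu$-mass at least $h_k$, and
distinct $k$-cells are at distance at least $4h_k$. Let $\sigma_*$ be the average
of the measure that gives mass $2^{-k}$ to every $k$-cell and its rotation
by~$\pi$.

An arc of length at most $\pi$ with $\sigma_*$-mass above $2^{1-k}$ meets three
$k$-cells, or three rotated ones. It thus contains one at distance at least $h_k$
from both of its endpoints. By~\eqref{eq:tent}, the inequality
$d_{\sigma_*}(x,y)>2^{1-k}$ therefore implies $\Delta(x,y)\ge ch_k^2\mu(x)$. As
$\log h_k=(3L)^k\log h_0$, the claim for $\sigma_*$ follows with
$\gamma=\log2/\log(3L)$.

For $\ell$, let $s=e^{-u/3}$ and consider the shorter arc between $\arg x$ and
$\arg y$. By Cauchy--Schwarz, its part within distance $s$ of the endpoints has
$\ell$-mass at most $Cs^{1/2}$. By~\eqref{eq:tent}, the remaining part has
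$\nu$-mass at most $Ce^{-u}/s$, and so $\ell$-mass at most $Cs$. Thus
$d_\ell(x,y)\le Ce^{-u/6}$.
\end{proof}

The other two lemmas identify the constant in~\eqref{eq:law}. Fix $K\in(1,2]$ and
put $c_K=K/(2(K-1))$. Let $\Delta_K(\alpha,\beta)$ be the value of $\Delta(x,y)$
when $x$ and $y$ have directions $\alpha$ and $\beta$, and $\mu(x)=1$,
$\mu(y)=K$. For sites $x$ and $y$ at levels $R$ and $KR$ we then have
\begin{equation}\label{eq:levels}
|\Delta(x,y)-R\Delta_K(\arg x,\arg y)|\le C.
\end{equation}

Let $\alpha\ne\beta$ tend to $\varphi$, with $\varphi$ lying between them. In the
notation of~\eqref{eq:tent}, we have $|x|\to1/m(\varphi)$ and
$|y-x|\to(K-1)/m(\varphi)$, and the law of sines gives
$(\beta'-\beta)/(\beta-\alpha)\to1/(K-1)$. At almost every $\varphi$ the
distribution function of $\nu$ has derivative $\kappa(\varphi)$. At such a point,
integration by parts in~\eqref{eq:tent} gives
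\begin{equation}\label{eq:taylor}
\frac{\Delta_K(\alpha,\beta)}{(\beta-\alpha)^2}\to
\frac{\kappa(\varphi)}{2m(\varphi)}\Big(1+\frac1{K-1}\Big)
=c_K\frac{\kappa(\varphi)}{m(\varphi)} .
\end{equation}
Let $\nu^*(\varphi)$ be the supremum of $\nu(I)/|I|$ over arcs $I\ni\varphi$.
Since always $|\beta'-\alpha|\le C_K|\beta-\alpha|$, formula~\eqref{eq:tent} also
gives
\begin{equation}\label{eq:max}
\Delta_K(\alpha,\beta)\le C_K(\beta-\alpha)^2\nu^*(\varphi)
\quad\text{if $|\beta-\alpha|\le1$ and $\varphi$ is between $\alpha$ and $\beta$.}
\end{equation}
By the weak-type maximal inequality, $\sqrt{\nu^*}$ is integrable.

\begin{lma}\label{lma:slow}
For every $\eta>0$ there exist $\xi>0$ and a measure $\sigma\le\ell$ such that
$d_\ell\le d_\sigma+\eta$, and
$$
c_K\,d_\sigma(\alpha,\beta)^2\le(1+\eta)\Delta_K(\alpha,\beta)
\quad\text{whenever }\Delta_K(\alpha,\beta)\le\xi .
$$
\end{lma}

\begin{proof}
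Call an arc $I$ from $\alpha$ to $\beta$, of length at most $\pi$,
$\xi$-\emph{bad} if $\Delta_K(\alpha,\beta)\le\xi$ and
$c_K\ell(I)^2>(1+\eta)\Delta_K(\alpha,\beta)$. Let $U_\xi$ be the union of the
interiors of the $\xi$-bad arcs.

Let $\varphi$ be a point with $\kappa(\varphi)>0$ at which the distribution
functions of $\nu$ and $\ell$ have derivatives $\kappa(\varphi)$ and
$\sqrt{\kappa(\varphi)/m(\varphi)}$. This holds $\ell$-almost everywhere.
By~\eqref{eq:taylor}, for small $s>0$ no arc of length less than $6s$ containing
$\varphi$ is bad. A longer arc containing $\varphi$ contains one of
$[\varphi-2s,\varphi-s]$ and $[\varphi+s,\varphi+2s]$, at distance at least $s$
from its endpoints. For small $s$ both intervals have positive $\nu$-mass, so
by~\eqref{eq:tent}, $\Delta_K$ is bounded below on such arcs. Hence
$\varphi\notin U_\xi$ for small $\xi$, and it follows that $\ell(U_\xi)\to0$ as
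$\xi\to0$. Choose $\xi$ with $\ell(U_\xi)\le\eta$, and let $\sigma$ be the
restriction of $\ell$ to the complement of $U_\xi$.
\end{proof}

Given $\xi_0,\dots,\xi_{N-1}\in(0,1]$, a \emph{chain} from $\alpha$ to $\psi$
with \emph{allowances} $(\xi_j)$ is a sequence of directions
$\alpha=\varphi_0,\dots,\varphi_N=\psi$ with
$\Delta_K(\varphi_j,\varphi_{j+1})\le\xi_j$ for all $j<N$.

\begin{lma}\label{lma:fast}
A chain from $\alpha$ to $\psi$ exists in each of the following cases:
\begin{enumerate}[(a)]
\item $\sum_{j<N}\sqrt{\xi_j}\ge C_K$, for a suitable constant $C_K$;
\item all $\xi_j$ equal $\xi$, and
$N\sqrt\xi\ge\sqrt{c_K}\,(d_\ell(\alpha,\psi)+\eta)$, where $\eta>0$ and $\xi$
is small depending only on $K$ and $\eta$.
\end{enumerate}
\end{lma}

\begin{proof}
Move from $\alpha$ to $\psi$ along an arc of $\ell$-mass $d_\ell(\alpha,\psi)$.
From $\varphi_j$, continue until $\Delta_K(\varphi_j,\cdot)$ reaches $\xi_j$, or
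the step has length one, or $\psi$ is reached, and let $\varphi_{j+1}$ be the
stopping point. Once at $\psi$, stay there. All but at most seven of the steps
needed to reach $\psi$ are \emph{full}, meaning that
$\Delta_K(\varphi_j,\varphi_{j+1})=\xi_j$. By~\eqref{eq:max}, the sum of
$\sqrt{\xi_j}$ over the full steps is at most $C_K\int\sqrt{\nu^*}$. This
proves~(a).

For (b), let $f_\xi(\varphi)$ be the supremum of $\sqrt\xi/|\beta_2-\beta_1|$ over
pairs with $|\beta_2-\beta_1|\le1$, $\Delta_K(\beta_1,\beta_2)=\xi$ and $\varphi$
strictly between $\beta_1$ and $\beta_2$. Let it be zero if there is no such
pair. The number of full steps is at most $\xi^{-1/2}$ times the integral of
$f_\xi$ along the arc. By~\eqref{eq:max} we have $f_\xi\le C_K\sqrt{\nu^*}$.
Pairs at distance at least $s$ contribute at most $\sqrt\xi/s$ to the supremum,
so~\eqref{eq:taylor} shows that $\limsup_{\xi\to0}f_\xi\le\sqrt{c_K\kappa/m}$
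almost everywhere. By dominated convergence, the integral of
$(f_\xi-\sqrt{c_K\kappa/m})^+$ over the circle tends to zero, and (b) follows.
\end{proof}

\section{Three two-type lemmas}

We now return to the random environment. Throughout, a radius is called large if
it exceeds a threshold that may depend on $R_*$ and on the fixed parameters, but
not on $G$.

\begin{lma}\label{lma:turn}
Let $\sigma$ be $\sigma_*$ or $\ell$, let $R$ be large, and let
$2\le u\le\frac19\log R$. Suppose that a path from $\org$ or $\ett$ visits $x$ at
level $R$ and later $y$ at level $R'\in[R,e^uR]$. If $X(y)\le0$, or if the path
is admissible and $G(R)/R\le e^{-3u}$, then $d_\sigma(x,y)\le Cu^{-\gamma}$.
\end{lma}

\begin{proof}
In both cases $X^+(y)\le2e^{-3u}R'$, by~\eqref{eq:budget} and the concavity of
$G$. Also $(R')^{-1/3}\le e^{-3u}$. Hence~\eqref{eq:excess} gives
$\Delta(x,y)\le6e^{-2u}R\le e^{-u}\mu(x)$, and Lemma~\ref{lma:cantor} applies.
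\end{proof}

Consider a geodesic from the initial site of type~$i$ to a site $z\in V_i$ with
$\mu(z)\ge R$, and let $x$ be its first site with $\mu(x)\ge R$. Applying
Lemma~\ref{lma:turn} between the levels $R^{(10/9)^j}$, and from the last of
these to $z$, we obtain for large $R$ that
\begin{equation}\label{eq:straight}
d_\sigma(x,z)\le C(\log R)^{-\gamma}.
\end{equation}

\begin{lma}\label{lma:gap}
Let $\sigma=\sigma_*$, or let $\sigma=\ell$ if $\ell\ne0$. With positive
probability, $\coex_0$ occurs and $d_\sigma(\varphi,\Theta_2)>0$ for some
direction $\varphi$.
\end{lma}

\begin{proof}
Choose directions $\varphi_1,\dots,\varphi_4$, in cyclic order, that divide the
circle into four arcs of equal $\sigma$-mass. Suppose that $\coex_0$ occurs, that
$\varphi_1,\varphi_3$ are at $d_\sigma$-distance zero from $\Theta_1$, and that
$\varphi_2,\varphi_4$ are at distance zero from $\Theta_2$. Follow geodesics
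towards remote sites of $V_1$ and $V_2$ whose directions are $d_\sigma$-close to
these four, until they first hit the curve $\{\mu=R\}$. By~\eqref{eq:straight},
for large $R$ the four hitting points lie in the same cyclic order. The first and
third are joined inside the curve through $V_1$, and the second and fourth through
$V_2$. This is impossible in the plane.

So on $\coex_0$ some direction is at positive distance from $\Theta_1$ or from
$\Theta_2$. The map $x\mapsto\ett-x$ exchanges the types and rotates limiting
directions by $\pi$, which preserves $\sigma$. The two alternatives are therefore
equally likely, and $\Pr(\coex_0)>0$ by~\cite{HP98}.
\end{proof}

The last lemma lets type~2 follow a chain.

\begin{lma}\label{lma:spiral}
Fix $K\in(1,2]$ and $\eta\in(0,1/4)$, let $R$ be large, and put $R_j=K^jR$.
Suppose that an admissible path ends at a site $x_0$ at level $R$, and that there
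is a chain from $\arg x_0$ to $\psi$ with $N\ge1$ steps and allowances
$\xi_j\le\eta$. If
\begin{equation}\label{eq:afford}
X^+(x_0)+\sum_{i\le j}\xi_iR_i+C_KR_j^{2/3}<(1-2\eta)G(R_j)
\quad\text{for all }j<N,
\end{equation}
then $x(R_N,\psi)$ is of type~2. If $x(R_N,\psi)$ is of type~2 for every $\psi$,
then type~1 infects no site after time $2R_N$.
\end{lma}

\begin{proof}
Let $(\varphi_j)$ be the chain, and extend the path by geodesics through the sites
$x_j=x(R_j,\varphi_j)$, $1\le j\le N$. By \eqref{eq:shape} and~\eqref{eq:levels},
$$
X(x_{j+1})-X(x_j)\le\xi_jR_j+CR_j^{2/3}.
$$
Let $v$ lie on the geodesic from $x_j$ to $x_{j+1}$. Since the excess is
non-decreasing, $X(v)$ is at most the left side of~\eqref{eq:afford}, and
$$
T(\org,v)\ge T(\org,x_j)+X(x_j)-X(x_{j+1})\ge(1-2\eta)R_j .
$$
By concavity, $G(T(\org,v))\ge(1-2\eta)G(R_j)$. The extended path is thus
admissible, and the first claim follows from Lemma~\ref{lma:adm}.

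A path from $\org$ that leaves $\{\mu\le R_N\}$ meets the curve $\{\mu=R_N\}$ at
a point of some edge. Any site nearest to that point is an endpoint of the edge,
so the path contains some $x(R_N,\psi)$. If all these sites are of type~2, then
type~1 is confined to $\{\mu\le R_N\}$, where $T(\org,\cdot)\le2R_N$.
\end{proof}

\section{Proof of Theorem~\ref{thm:time}}

In this section $\eps=\lambda-1$ is a constant and $G(t)=\eps t$. We work on
$\coex_0$.

\begin{proof}[Proof of the upper bound in~\eqref{eq:law}]
Fix $K\in(1,2]$ and $\eta\in(0,1/4)$, and put
$$
R=\eps^{-4},\qquad\xi=(1-4\eta)\eps\,\frac{K-1}K,\qquad
N=\big\lceil\sqrt{c_K/\xi}\,(\rho+2\eta)\big\rceil .
$$
Let $\eps$ be small. For every direction $\psi$, the definition of $\rho$
and~\eqref{eq:straight} provide a site $x_0\in V_2$ at level $R$ with
$d_\ell(\arg x_0,\psi)\le\rho+\eta$. A geodesic from $\ett$ to $x_0$ is
admissible and has $X^+(x_0)=0$. By Lemma~\ref{lma:fast}(b) there is a chain of
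$N$ steps from $\arg x_0$ to $\psi$ with allowances $\xi$.
Condition~\eqref{eq:afford} holds, because $\sum_{i\le j}\xi R_i\le(1-4\eta)\eps R_j$
and $R_j^{2/3}\le\eps^{4/3}R_j$. Lemma~\ref{lma:spiral} gives
$\zeta_\lambda\le2\eps^{-4}K^N$. Since $\log K\le K-1$,
$$
\limsup_{\eps\to0}\sqrt{2\eps}\,\log\zeta_\lambda
\le\frac{K(\rho+2\eta)}{\sqrt{1-4\eta}} .
$$
Now let $\eta\to0$ and $K\to1$.
\end{proof}

\begin{proof}[Proof of the lower bound in~\eqref{eq:law}]
Each site of the infinite set $V_1$ is of type~1 for small $\eps$, so
$\zeta_\lambda\to\infty$, and we may assume that $\rho>0$. Choose $\varphi$ with
$d_\ell(\varphi,\Theta_2)=\rho$. Fix $K\in(1,2]$ and $\eta\in(0,\rho/4)$, and
take $\sigma$ and $\xi$ from Lemma~\ref{lma:slow}. We first choose $R$ large and
then $\eps$ small. We can then assume that every type~2 site at level $R$ belongs
to $V_2$ and has its direction within $d_\ell$-distance $\eta$ of $\Theta_2$. Put
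$R_j=K^jR$.

Suppose that $x_N=x(R_N,\varphi)$ is of type~2 for some $N\ge1$. Take an
admissible path to it, and for $j<N$ let $x_j$ be its first site with
$\mu\ge R_j$. Put $b_j=(X^+(x_{j+1})-X^+(x_j))/R_j\ge0$. By~\eqref{eq:budget} we
have $X^+(x_j)\le(1+\eta)\eps R_j$. Hence $b_j\le4\eps$, and summation by parts
gives
$$
\sum_{j<N}b_j\le\frac{X^+(x_N)}{R_{N-1}}
+\sum_{j=1}^{N-1}X^+(x_j)\frac{K-1}{R_j}\le(1+\eta)\eps\big(1+(K-1)N\big).
$$
By \eqref{eq:excess} and~\eqref{eq:levels},
$$
\Delta_K(\arg x_j,\arg x_{j+1})\le b_j+CR_j^{-1/3}\le\xi .
$$
Lemma~\ref{lma:slow} and the Cauchy--Schwarz inequality now give
\begin{align*}
d_\sigma(x_0,x_N)&\le\sqrt{\frac{1+\eta}{c_K}}
\Big(\Big(N\sum_{j<N}b_j\Big)^{1/2}+C_KR^{-1/6}\Big)\\
&\le(1+\eta)\sqrt{2\eps}\,\big((K-1)N+1\big)+C_KR^{-1/6}.
\end{align*}
Recall that $d_\ell\le d_\sigma+\eta$, and note that $|\arg x_N-\varphi|\le C/R$.
For $R$ large and $\eps$ small it follows that
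$$
\rho\le4\eta+(1+\eta)\sqrt{2\eps}\,(K-1)N .
$$
For the largest $N$ that violates this inequality, $x(R_N,\varphi)$ is thus of
type~1, and so $\zeta_\lambda\ge R_N/2$. Hence
$$
\liminf_{\eps\to0}\sqrt{2\eps}\,\log\zeta_\lambda
\ge\frac{\rho-4\eta}{1+\eta}\cdot\frac{\log K}{K-1}.
$$
Again let $\eta\to0$ and $K\to1$.
\end{proof}

\begin{proof}[Proof of the remaining claims]
The function $m$ is the support function of the polar body $A^\circ$. By
Cauchy--Schwarz, and the Blaschke--Santal\'o inequality
$|A|\,|A^\circ|\le\pi^2$ for the areas of a symmetric convex body and its polar
(see~\cite{Sch}),
$$
\Big(\int d\ell\Big)^2\le\int m\,d\nu\int m^{-2}\,d\varphi
=2|A^\circ|\cdot2|A|\le4\pi^2 .
$$
As $d_\ell$ is at most half the total mass of $\ell$, we get $\rho\le\pi$. If
$\ell=0$ then $\rho=0$. If $\ell\ne0$, then $\rho>0$ with positive probability by
Lemma~\ref{lma:gap}.

For~\eqref{eq:quasi}, work on the event of Lemma~\ref{lma:gap} with
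$\sigma=\sigma_*$, and let $d_\sigma(\varphi,\Theta_2)=3\eta>0$. Choose $R_0$
large and then $\eps$ small, so that every type~2 site at level $R_0$ has its
direction within $d_\sigma$-distance $\eta$ of $\Theta_2$. Define
$$
R_{j+1}=e^{u_j}R_j,\qquad u_j=\tfrac19\min\{\log R_j,\log(1/\eps)\},
$$
and apply Lemma~\ref{lma:turn} to an admissible path between consecutive levels.
The steps with $R_j\le1/\eps$ change its direction by at most
$C(\log R_0)^{-\gamma}\le\eta$ in total. Each later step changes it by at most
$C(\log(1/\eps))^{-\gamma}$, and multiplies the radius by $\eps^{-1/9}$. So
$x(R_N,\varphi)$ is of type~1 as long as there have been at most
$c\eta(\log(1/\eps))^\gamma$ later steps. This gives
$\log\zeta_\lambda\ge c\eta(\log(1/\eps))^{1+\gamma}$ for small $\eps$, and
\eqref{eq:quasi} follows with exponent $1+\gamma/2$.
\end{proof}

\section{Proof of Theorem~\ref{thm:test}}

Write $G_1(t)=\int_0^t\eps$, so that $G=aG_1$.

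\begin{proof}[Proof of parts (a) and (b)]
Let $\sigma=\sigma_*$ in part~(a) and $\sigma=\ell$ in part~(b). We claim that
there is a sequence $R_j\to\infty$ with the following property. For every
$\eta>0$, all large $k$, all $N>k$ and all $a\le1$, an admissible path ending at a
site $y$ at level $R_N$ visits a site $x$ at level $R_k$ with
$d_\sigma(x,y)\le\eta$.

In part~(a), fix $\alpha\in(1/(1+\gamma),1)$, and let $R_{j+1}=e^{u_j}R_j$ with
$R_0=e$ and $u_j=\frac19(\log R_j)^\alpha$. For large $j$,
$$
G_1(R_j)/R_j\le R_j^{-1/2}+\eps(R_j^{1/2})\le e^{-3u_j}.
$$
By Lemma~\ref{lma:turn}, we can find $x$ with
$d_\sigma(x,y)\le C\sum_{j\ge k}u_j^{-\gamma}$. The series converges, since
$u_j\ge cj^{\alpha/(1-\alpha)}$ and $\gamma\alpha>1-\alpha$.

In part~(b), take $K=2$ and $R_j=2^j$, and apply Lemma~\ref{lma:slow} with
$\eta/2$ in place of $\eta$. By \eqref{eq:excess}, \eqref{eq:budget}
and~\eqref{eq:levels}, for large $k$ we can find $x$ with
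$$
d_\ell(x,y)\le\frac\eta2+C\sum_{j\ge k}\Big(\sqrt{2^{-j}G_1(2^j)}+2^{-j/6}\Big).
$$
This series converges too, because
$\sqrt{2^{-j}G_1(2^j)}\le2^{-j/2}+\sum_{0\le i<j}2^{(i-j)/2}\sqrt{\eps(2^i)}$ and
$\sum_i\sqrt{\eps(2^i)}<\infty$. The claim is proved.

Now work on the event of Lemma~\ref{lma:gap}, with
$d_\sigma(\varphi,\Theta_2)=3\eta>0$. Choose $k$ as in the claim, and so large
that all sites of $V_2$ at level $R_k$ have directions within distance $\eta$ of
$\Theta_2$. There is a random $a_0>0$ such that, for $a\le a_0$, these are the
only type~2 sites at that level. For such $a$, the claim shows that
$x(R_N,\varphi)$ is of type~1 for all large $N$, while the infinite set $V_2$ is
of type~2. So $\coex$ occurs for all $a\le a_0$. Since the event of
Lemma~\ref{lma:gap} has positive probability, $\Pr(\coex)>0$ for all small $a$.
\end{proof}

\begin{proof}[Proof of part (c)]
Let $a<a'\le1$, and suppose that type~2 occupies infinitely many sites for the
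value $a$. We show that type~1 occupies finitely many for the value $a'$. Choose
$\eta>0$ with $a+4\eta<(1-2\eta)a'$, take $K=2$, and let $R$ be large. Some path
that is admissible for $a$, and hence for $a'$, ends at a site $x_0$ at level
$R$. By~\eqref{eq:budget}, it has $X^+(x_0)\le(a+\eta)G_1(R)$.

Put $R_j=2^jR$ and $\xi_j=\eta\eps(R_j)$. Then $\sum_j\sqrt{\xi_j}=\infty$. By
Lemma~\ref{lma:fast}(a), there is an $N$ such that every direction can be reached
from $\arg x_0$ by a chain of $N$ steps with these allowances. Since $\eps$ is
non-increasing, $\sum_{i\le j}\xi_iR_i\le2\eta G_1(R_j)$. Since
$G_1(R_j)\ge R_j\eps(R_j)\ge R_j^{3/4}$, we also have
$C_KR_j^{2/3}\le\eta G_1(R_j)$. Hence \eqref{eq:afford} holds with $G=a'G_1$, and
type~1 is surrounded by Lemma~\ref{lma:spiral}.

This argument applies to all pairs $a<a'$ on the almost sure
event~\eqref{eq:shape}. On that event, coexistence therefore occurs for at most
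one value of $a$. The coexistence events for different values of $a$ are thus
almost surely disjoint, and only countably many of them can have positive
probability.
\end{proof}

\end{document}
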